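\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\AAA{{\mathbf A}}
\def\PP{{\mathbf P}}
\def\QQ{{\mathbf Q}}
\def\ZZ{{\mathbf Z}}
\def\cO{\mathcal{O}}
\def\cJ{\mathcal{J}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\fra{\mathfrak{a}}
\def\frb{\mathfrak{b}}
\def\frc{\mathfrak{c}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\LCT}{LCT}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divi}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Log canonical thresholds and monomial ideals]{Log canonical thresholds in a fixed dimension: realization by monomial ideals}
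\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strengthening the Ascending Chain Condition, we show that the log canonical threshold of a function on a smooth $n$-dimensional variety is the threshold of a monomial ideal in $2n+O(\log\log n)$ variables. Thresholds on arbitrary $n$-dimensional log canonical pairs are also monomial thresholds in boundedly many variables, under a necessary condition on the boundary coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Consider a nonzero regular function $f$ on a smooth variety $X$, vanishing at a point $p$, and its log canonical threshold $\lct_p(f)$. We write $\cT_n$ for the set of these numbers when $\dim X=n$. The ground field is algebraically closed of characteristic zero, and by the Lefschetz principle we take it to be ${\mathbf C}$.

The simplest thresholds are those of monomial ideals, which are read off from the Newton polyhedron \cite{How}. Let $\cM_N$ consist of $0$ and the thresholds of proper nonzero monomial ideals in $N$ variables. We will use an explicit subset of $\cM_N$. Put
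$$\cS:=\{p/q\mid p\in\ZZ_{\geq 0},\ q\in\ZZ_{>0},\ p^2\leq q\},$$
and let $\Sigma_N$ be the set of sums of $a$ unit fractions $1/m_i$ and $b$ elements of $\cS$, with $a+2b\leq N$. Lemma~\ref{plane} shows that $\Sigma_N\subseteq\cM_N$.

\begin{theorem}\label{smooth}
If $n\geq 1$ and $N=2n+\lceil\log_2\log_2(3n)\rceil+11$, then
$$\cT_n\subseteq\Sigma_N\subseteq\cM_N.$$
\end{theorem}

Only finitely many elements of $\cS$ exceed a given positive number, so $\Sigma_N$ has no infinite strictly increasing sequence. The theorem therefore contains the Ascending Chain Condition (ACC) for $\cT_n$, conjectured by Shokurov \cite{Sho} and proved by Ein and Musta\c{t}\u{a} \cite{EM} (see also \cite{dFEM}). Its proof uses neither generic limits nor the Minimal Model Program.

Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX} proved the ACC for all log canonical pairs, and our second result treats that setting. For $I\subseteq[0,1]$, let $\LCT_n(I)$ be the set of thresholds $\lct(X,\Delta;D)$, where $(X,\Delta)$ is a log canonical pair of dimension at most $n$, the nonzero coefficients of $\Delta$ lie in $I$, and $D\neq 0$ is an effective $\QQ$-Cartier Weil divisor.

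\begin{theorem}\label{general}
For $I\subseteq[0,1]$, the following are equivalent.
\begin{enumerate}
\item[i)] There is $N$ such that $1-b\in\cM_N$ for all $b\in I$.
\item[ii)] For every $n$ there is $N$ such that $\LCT_n(I)\subseteq\Sigma_N\subseteq\cM_N$.
\end{enumerate}
\end{theorem}

Condition i) holds for every finite set of rational numbers, and for the standard coefficients $1-1/m$. In particular, the thresholds on all $n$-dimensional log canonical varieties already occur on a single affine space. For quotient singularities this was shown in \cite{EM}, with no change of dimension. We also obtain an arithmetic characterization of the sets of thresholds that occur in bounded dimension (Corollary~\ref{characterization}).

Earlier results on the structure of these sets concern their accumulation points. These are thresholds of lower dimension by \cite{dFM}, \cite{Kol1} and \cite{HMX}, and Liu, Meng and Xie \cite{LMX} describe how the accumulation points of first order are approached. Koll\'ar \cite[\S2]{Kol1} raised the possibility that Newton polyhedra in $n$ variables produce all of $\cT_n$, as they do for $n=2$. Theorem~\ref{smooth} gives such a statement after roughly doubling the number of variables. We do not determine the least admissible $N$; it is at least $n$ (Remark~\ref{lower}). In Theorem~\ref{general} our $N$ is not explicit, because the proof uses the lower bound for volumes from \cite{HMX}.

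Both proofs approximate a threshold from below by at most $n$ rational numbers whose denominators are controlled by the successive errors. Section~2 turns such approximations into monomial ideals. In Section~3 we construct them on smooth varieties, from the monodromy of linear slices. In Section~4 we construct them in general, by making some arguments of \cite{HMX} quantitative.

\section{Getting monomial ideals from approximations}

We write $\den(x)$ for the reduced denominator of $x\in\QQ$, and $\varphi$ for Euler's function. Clearly $\Sigma_N+\Sigma_{N'}\subseteq\Sigma_{N+N'}$.

\begin{lemma}\label{plane}
We have $\Sigma_N\subseteq\cM_N$.
\end{lemma}

\begin{proof}
By \cite{How}, the threshold of a monomial ideal is the largest $c$ such that $(1/c,\ldots,1/c)$ lies in its Newton polyhedron. It is additive for sums of ideals in disjoint sets of variables. Since $1/m\in\cM_1$, it suffices to show that $p/q\in\cM_2$ when $p\geq2$ and $p^2\leq q$. Write $q=j(p-1)+i$ with $0\leq i<p-1$, so that $j>i$. Both generators of $(x^q,x^iy^j)$ have degree $q$ for the weights $(1,p-1)$. The segment joining their exponents crosses the diagonal, and does so at $(q/p,q/p)$.
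\end{proof}

The next lemma uses the greedy algorithm of Fibonacci and Sylvester.

\begin{lemma}\label{greedy}
Let $x\in[0,1]$ be a rational number with numerator $p$, and let $j\geq0$ be an integer. Then $x\in\Sigma_{j+2}$ in each of the following cases:
$$\text{{\rm a)} }\ p\cdot x^{2^j}\leq1;\qquad\qquad \text{{\rm b)} }\ j\geq1\ \text{ and }\ p\leq2^{2^{j-1}}.$$
\end{lemma}

\begin{proof}
For $x=p/q>0$ and $m=\lceil1/x\rceil$, put $G(x)=x-1/m=(mp-q)/(mq)$, and put $G(0)=0$. Since $0\leq mp-q<p$, the map $G$ does not increase numerators, and $G(x)\leq\min\{x^2,1/2\}$. In both cases we get $p\cdot G^j(x)\leq1$, hence $G^j(x)\in\cS$.
\end{proof}

\begin{proposition}\label{chain1}
Let $c\in(0,1]$, let $c_0=0,c_1,\ldots,c_n=c$ be rational numbers in $[0,c]$, and let $M_1,\ldots,M_n\geq1$. Suppose that
$$c-c_{k-1}\leq\frac{3n}{M_k}\quad\text{and}\quad\varphi(\den(c_k))\leq M_1\cdots M_k\qquad(1\leq k\leq n).$$
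Then $c\in\Sigma_{2n+\kappa}$, where $\kappa=\lceil\log_2\log_2(3n)\rceil+11$.
\end{proposition}

\begin{proof}
Replacing $c_k$ by $\max_{j\leq k}c_j$, we may assume that the sequence is nondecreasing. Put
$$L=512\log_2(3n),\qquad L_k=\max\{L,\log_2M_k\},\qquad\Lambda_k=L_1+\cdots+L_k,$$
so that $\kappa=\lceil\log_2L\rceil+2$. If $q$ has $\omega$ distinct prime factors, then $q\leq(\omega+1)\varphi(q)$ and $\varphi(q)\geq2^{\omega-1}$. Since $\Lambda_k\geq512$ for $k\geq1$, this gives
$$\log_2\den(c_k)\leq\Lambda_k+\log_2(\Lambda_k+2)\leq1.02\,\Lambda_k.$$
The bound $1.02\,\Lambda_k$ also holds for $k=0$, with $\Lambda_0=0$.

We prove by induction on $k$ that $c_k\in\Sigma_{2k+\kappa}$, the case $k=0$ being clear. Fix $k\geq1$ and put $t_r=\Lambda_{k-r}+\Lambda_k$. There is $r$ with $1\leq r\leq k$ and
\begin{equation}\label{block}
1.03\,t_r\leq(4^{r-1}+1)L_{k-r+1}.
\end{equation}
Indeed, otherwise the equalities $t_{r-1}-t_r=L_{k-r+1}$ would give
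$$2=\frac{t_0}{t_k}<\prod_{r\geq1}\Bigl(1+\frac{1.03}{4^{r-1}+1}\Bigr)<1.515\cdot1.206\cdot1.061\cdot e^{1.03/48}<2.$$

If $L_{k-r+1}=L$, then (\ref{block}) gives $\log_2\den(c_k)\leq2^{2r-1}L$. Lemma~\ref{greedy}b), with $j=2r+\lceil\log_2L\rceil$, shows that $c_k\in\Sigma_{2r+\kappa}$.

If $L_{k-r+1}>L$, then $x=c_k-c_{k-r}$ satisfies
$$0\leq x\leq3n\cdot2^{-L_{k-r+1}}\leq2^{-\frac{511}{512}L_{k-r+1}}\quad\text{and}\quad\log_2\den(x)\leq1.02\,t_r.$$
As $1.02/1.03<511/512$, we deduce from (\ref{block}) that $\den(x)\cdot x^{4^{r-1}+1}\leq1$. Lemma~\ref{greedy}a), with $j=2r-2$, gives $x\in\Sigma_{2r}$. We conclude by applying the inductive hypothesis to $c_{k-r}$.
\end{proof}

For singular varieties a cruder statement is enough.

\begin{lemma}\label{chain2}
Given $n$ and $C\geq1$, there is $N$ with the following property. If $0=c_0<c_1<\cdots<c_l\leq1$ are rational, $l\leq n$, and $\den(c_i)\leq C(c_i-c_{i-1})^{-n}$ for all $i\geq1$, then $c_l\in\Sigma_N$.
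\end{lemma}

\begin{proof}
Put $\delta_i=c_i-c_{i-1}$. Let $i_1<\cdots<i_s=l$ be the indices $i$ such that $\delta_i\geq\delta_j$ for all $j>i$, and let $i_0=0$. Then $\delta_{i_a}=\max_{j>i_{a-1}}\delta_j$. Hence $x=c_{i_a}-c_{i_{a-1}}$ satisfies $x\leq n\delta_{i_a}$, and
$$\den(x)\leq C^2\delta_{i_a}^{-2n}\leq C^2n^{2n}x^{-2n}.$$
Lemma~\ref{greedy} now applies to $x$ with $j$ depending only on $n$ and $C$: use a) if $x\leq1/2$, and b) otherwise. Finally, $c_l$ is the sum of at most $n$ such numbers $x$.
\end{proof}

\section{The proof for smooth varieties}

We denote the log discrepancy of a divisorial valuation $u$ by $A(u)$, and write $A(E)$ for $A(\ord_E)$. Let $c=\lct_p(f)\in\cT_n$. We may assume that $c<1$.

Choose a divisor $E$ computing $c$. After cutting by general hyperplanes, which only lowers $n$, we may assume that the center of $E$ is a closed point. Put $v=\ord_E/\ord_E(f)$ and $\fra=\{g\mid v(g)\geq1\}$. This ideal contains $f$ and vanishes only at that point. Using \'etale coordinates, we transfer $v$ and $\fra$ to the origin of $X=\AAA^n$. Thus
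$$v(\fra)=1,\qquad A(v)=c,\qquad(X,\fra^c)\text{ is log canonical}.$$

Choose linear subspaces $0=\Pi_0\subset\Pi_1\subset\cdots\subset\Pi_n=X$, with $\Pi_{k+1}$ general among those of dimension $k+1$ containing $\Pi_k$. Take coordinates such that $\Pi_k=\{x_{k+1}=\cdots=x_n=0\}$, and write $X=\AAA^k\times B_k$, where $B_k=X/\Pi_k$. For $k<n$, the restriction of $v$ to the function field of $B_k$ is a divisorial valuation centered at the origin. Let $\sigma_k>0$ be its log discrepancy. Note that $\sigma_0=c$, and put $\sigma_n=0$.

We will twice slice $X$ along a curve in the base. Let $k<n$, let $B'\to B_k$ be a smooth birational model, and let $P\subset B'$ be a prime divisor over the origin. Let $\Gamma\subset B'$ be a curve cut out by general members of a base point free linear system. We work near a point of $\Gamma\cap P$, where a local equation $s$ of $P$ is a parameter on $\Gamma$. For a divisorial valuation $u$ over $Z=\AAA^k\times\Gamma$, put $a(u)=A(u)-u(s)$. If $(X,\frc^c)$ is log canonical, then
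\begin{equation}\label{slice}
a(u)+A(P)\,u(s)\geq c\cdot u(\frc\cdot\cO_Z).
\end{equation}
Indeed, the crepant pull-back of this pair to $\AAA^k\times B'$ has coefficient $1-A(P)$ along $\AAA^k\times P$. By Bertini's Theorem, a log resolution of it restricts over $\Gamma$ to a log resolution with the same numerical data.

Our first goal is to bound the multiplicity of $\fra\cdot\cO_{\Pi_k}$. The argument combines Viehweg's fiber product trick \cite{Vie} with restriction of multiplier ideals to a diagonal, as in \cite{DEL}.

\begin{proposition}\label{power}
For $0\leq k<n$ we have $\sigma_k\leq c$, and $x_{k+1}^l\in\fra\cdot\cO_{\Pi_{k+1}}$ for some positive integer $l\leq3n/\sigma_k$.
\end{proposition}

\begin{proof}
Write $\sigma=\sigma_k$, and put $m=\lceil1/\sigma\rceil+1$ and $l=m(n-k)$. Let $X_m=(\AAA^k)^m\times B_k$, with projections $p_i\colon X_m\to X$ and diagonal $\delta\colon X\to X_m$. Let $\frb=\prod_ip_i^{-1}\fra$, and consider the multiplier ideal $J=\cJ(X_m,\frb^c)$.

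We first show that $\delta^*G\in\fra$ for every $G\in J$. Choose compatible smooth models of $X$ and $B_k$ on which $E$ dominates a divisor $P$. Near a general point of $E$ there are analytic coordinates $(z,y,\xi)$, with $E=\{z=0\}$ and $\xi\in{\mathbf C}^k$, in which the map to the model of $B_k$ is $(z^b,y)$. Write the map to $\AAA^k$ as $\Phi(z,y,\xi)$, and let $d=\ord_E(\fra)$. We have $A(E)=cd$ and $bA(P)=\sigma d$. Comparing Jacobians, we find that $\det(\partial\Phi/\partial\xi)$ has order $(c-\sigma)d$ in $z$. In particular $\sigma\leq c$, and so $l\leq3n/\sigma$.

Using $\Phi(z,y,\xi_i)$ in the $i$th factor gives a map $\Psi(z,y,\xi_1,\ldots,\xi_m)$ to $X_m$, injective where $z\neq0$. Its Jacobian has order $m(c-\sigma)d+\sigma d-1$ in $z$, and $\Psi^{-1}\frb\subseteq(z^{md})$. If $G\in J$, then $|G|^2/|\frb|^{2c}$ is locally integrable, and changing variables gives
$$\ord_z(\Psi^*G)>cmd-m(c-\sigma)d-\sigma d=(m-1)\sigma d\geq d.$$
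Setting $\xi_1=\cdots=\xi_m$, we get $\ord_E(\delta^*G)\geq d$, that is, $\delta^*G\in\fra$.

Now apply (\ref{slice}) to $\fra$ and the blow-up of the origin of $B_k$, whose divisor has log discrepancy $n-k$. By our choice of flag we can take $\Gamma=\Pi_{k+1}/\Pi_k$, so $Z=\Pi_{k+1}$ and $s=x_{k+1}$. Let $Z_m=(\AAA^k)^m\times\Gamma\subseteq X_m$. We claim that $s^l\in\cJ(Z_m,(\frb\cdot\cO_{Z_m})^c)$. In other words, every divisor $F$ over $Z_m$ satisfies
\begin{equation}\label{claim}
l\cdot\ord_F(s)+A(F)>c\cdot\ord_F(\frb).
\end{equation}
If $\ord_F(s)=0$, then $\ord_F(\frb)=0$ and this is clear. Otherwise, take a log resolution $W\to Z$ of $s\cdot\fra\cdot\cO_Z$. Through each $p_i$, the valuation $\ord_F$ has a center on $W$, lying over $s=0$. Near this center, complete $ds/s$ to a basis of logarithmic $1$-forms by $\omega_{i1},\ldots,\omega_{ik}$, and write
$$\frac{ds}{s}\wedge dx_1\wedge\cdots\wedge dx_k=\phi_i\cdot\frac{ds}{s}\wedge\omega_{i1}\wedge\cdots\wedge\omega_{ik}.$$
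The order of $\phi_i$ along a boundary component $E'$ is $a(\ord_{E'})$, and $\phi_i$ is a unit off the boundary. Hence (\ref{slice}) implies
$$\ord_F(\phi_i)+(n-k)\ord_F(s)\geq c\cdot\ord_F(p_i^{-1}\fra).$$
A wedge product of pull-backs of logarithmic forms has at most a simple pole along $F$. Therefore $A(F)-\ord_F(s)\geq\sum_i\ord_F(\phi_i)$, and (\ref{claim}) follows by summing over $i$.

The Restriction Theorem \cite[\S9.5.A]{Laz} says that $\cJ(Z_m,(\frb\cdot\cO_{Z_m})^c)\subseteq J\cdot\cO_{Z_m}$. So some $G\in J$ restricts to $s^l$, and then $\delta^*G\in\fra$ restricts to $x_{k+1}^l$ on $\Pi_{k+1}$.
\end{proof}

Let $g$ be a general element of $\fra$ of large degree $d_0>n$. Then $v(g)=1$ and $(X,c\cdot\divi(g))$ is log canonical. For $1\leq k\leq n$, the polynomial $g|_{\Pi_k}$ defines a hypersurface of degree $d_0$ in $\PP^k$, smooth away from the origin. It is singular at the origin, since $c<1$. Let $\mu_k\geq1$ be its Milnor number, and put $M_k=3n/\sigma_{k-1}$.

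\begin{corollary}\label{milnor}
We have $\mu_k\leq M_1\cdots M_k$.
\end{corollary}

\begin{proof}
Let $e_k$ be the Samuel multiplicity of $\fra\cdot\cO_{\Pi_k}$, with $e_0=1$. The element $x_{k+1}^l$ of Proposition~\ref{power} and $k$ general elements of $\fra$ generate an ideal on $\Pi_{k+1}$ of multiplicity $le_k$ at the origin. Hence $e_{k+1}\leq M_{k+1}e_k$.

It remains to see that $\mu_k\leq e_k$. At a point over the origin on a log resolution, $\fra\cdot\cO_{\Pi_k}$ is generated by a nonconstant monomial $z^b$, and $g=z^bg'$, where $g'$ is a unit or a further coordinate. In both cases $z^b$ lies in the ideal of the partial derivatives of $g$. Thus $\fra\cdot\cO_{\Pi_k,0}$ is contained in the integral closure of the Jacobian ideal of $g|_{\Pi_k}$, whose multiplicity is $\mu_k$.
\end{proof}

We now construct the approximations. For $k=n$, the next statement comes from the classical link between log canonical thresholds and monodromy (see \cite{Mal}, \cite{Var}). For $k<n$, the number $c_k$ is a slope of a weight function of the kind studied in \cite{MN}.

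\begin{proposition}\label{slope}
For $1\leq k\leq n$, there is a rational number $c_k\in[c-\sigma_k,c]$ with $\varphi(\den(c_k))\leq\mu_k$.
\end{proposition}

\begin{proof}
Write $\sigma=\sigma_k$. If $k<n$, write the restriction of $v$ to $B_k$ as $\ord_P/t_0$, and form $Z=\AAA^k\times\Gamma$ using a very ample linear system. If $k=n$, take $Z=X\times\AAA^1$, with last coordinate $s$, and $t_0=1$. Let $h(x,s)$ be the pull-back of $g$ to $Z$, so that $h(x,0)=g|_{\Pi_k}$. In both cases
\begin{equation}\label{below}
a(u)\geq c\cdot u(h)-\sigma t_0\,u(s)
\end{equation}
for all $u$, and there is $u_0$ centered at the origin of $Z$ with
$$u_0(s)=1,\qquad u_0(h)=t_0,\qquad a(u_0)=(c-\sigma)t_0.$$
For $k<n$ the inequality is (\ref{slice}), and $u_0$ comes from a component of the slice of $E$. For $k=n$ it follows by taking the product of a log resolution with $\AAA^1$, and $u_0$ is the monomial extension of $v$ with $u_0(s)=1$.

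\emph{Definition of $c_k$.} Take a log resolution $W\to Z$ of $sh$, an isomorphism where $sh\neq0$, on which the divisor of $u_0$ appears. Let $E_i$ be the components of $\divi(sh)$ on $W$. Let $s_i$ and $h_i$ be the orders of $s$ and $h$ along $E_i$, and let $a_i=a(\ord_{E_i})$. Take $t$ in a small interval $(t_0-\epsilon,t_0)$ containing none of the ratios $h_i/s_i$. Call $(i,j)$ a \emph{crossing pair} if
$$E_i\cap E_j\neq\emptyset,\qquad h_i<ts_i,\qquad h_j>ts_j.$$
Such a pair has unique positive weights for which the monomial valuation $u$ along $E_i\cap E_j$ satisfies $u(s)=1$ and $u(h)=t$. The value $a(u)$ is an affine function of $t$ with rational coefficients. Let $\psi(t)$ be the minimum of these functions.

Apply the Koll\'ar--Shokurov Connectedness Theorem \cite[Theorem~5.48]{KM} to the effective divisor $\divi(s)+(c-\sigma)\divi(h)$. It says that the union of the $E_i$ with $a_i\leq(c-\sigma)h_i$ is connected near the fiber over the origin. This union contains the strict transform of $\{s=0\}$, where $h_i=0$, and the divisor of $u_0$, where $h_i>ts_i$. So it contains a crossing pair. Together with (\ref{below}), this gives
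$$ct-\sigma t_0\leq\psi(t)\leq(c-\sigma)t.$$
After decreasing $\epsilon$, we have $\psi(t)=c_kt+\beta$ with $c_k,\beta\in\QQ$. The two bounds agree at $t_0$, hence $c-\sigma\leq c_k\leq c$.

\emph{A family of hypersurfaces.} Let $q=\den(c_k)$. Choose $t=\ell/e$ in our interval such that $e\beta\in\ZZ$ and $\ell$ is prime to $eq$. For instance, if $e_0\geq2$ is a common denominator of $c_k$ and $\beta$, take for $e$ a large power of $e_0$, and take $\ell\equiv1\pmod{e_0}$. For a general constant $\lambda$ and small $\tau$, let $Y_\tau\subset\PP^k$ be the hypersurface of degree $d_0$ given by
$$h(x,\tau^e)=\lambda\tau^\ell.$$
It is smooth for $\tau\neq0$. Indeed, the discriminant of $h(x,s)-T$ is a nonzero germ in $(s,T)$, so it vanishes on only finitely many of the curves $(\tau^e,\lambda\tau^\ell)$. Let $\eta_\tau$ be the residue of $dx/(h-\lambda\tau^\ell)$, where $dx=dx_1\wedge\cdots\wedge dx_k$. This is a holomorphic form on $Y_\tau$, since $d_0>k$. Write $\|\eta_\tau\|$ for its $L^2$ norm. We claim that, for real $\zeta$,
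\begin{equation}\label{integral}
\int_{|\tau|\ll1}\|\eta_\tau\|^2\,|\tau|^{-2\zeta}\,\Bigl|\frac{d\tau}{\tau}\Bigr|^2<\infty\quad\Longleftrightarrow\quad\zeta<\zeta_0:=e(\psi(t)-t).
\end{equation}

Note that $\zeta_0<0$. The family is smooth near infinity, so that part of the integral converges for all $\zeta<0$. Over $\tau\neq0$, the map $(x,\tau)\mapsto(x,\tau^e)$ identifies the affine part of the family with the level set $\{\rho=\lambda^e\}$ of $\rho=h^e/s^\ell$. Up to a constant, $\frac{d\tau}{\tau}\wedge\eta_\tau$ is the quotient of $\frac{ds}{s}\wedge\frac{dx}{h}$ by $\frac{d\rho}{\rho}$.

Near a point of $W$ over $s=0$, we can choose equations $z_i$ for the $E_i$ through that point such that $\rho=\prod z_i^{eh_i-\ell s_i}$, because the exponents are nonzero. The form $\frac{ds}{s}\wedge\frac{dx}{h}$ is $\prod z_i^{a_i-h_i}$ times a generator of the logarithmic top forms. In the coordinates $u_i=-\log|z_i|$, the local contribution to (\ref{integral}) is thus comparable to the integral of
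$$\exp\Bigl(-2\sum_iu_i\,(a_i-h_i-\zeta s_i/e)\Bigr)$$
over the polyhedron $\{u_i\gg0,\ \sum_iu_i(h_i-ts_i)={\rm const}\}$. This converges exactly when the sum in the exponent is positive on every extremal ray of the recession cone. These rays correspond to the crossing pairs through the point, and for each of them the condition reads $\zeta<e(a(u)-t)$. This proves (\ref{integral}).

\emph{Monodromy.} Let $H=H^{k-1}(Y_\tau,{\mathbf C})$. We have $\|\eta_\tau\|^2=Q([\eta_\tau],[\eta_\tau])$ for a monodromy invariant Hermitian form $Q$, given by the cup product. By the Monodromy Theorem and the regularity of the Gauss--Manin connection \cite{Del},
$$[\eta_\tau]=\sum_\alpha\tau^\alpha\exp(\Theta\log\tau)\,\xi_\alpha(\tau).$$
Here the $\alpha\in[0,1)$ are rational, the $e^{2\pi i\alpha}$ are the eigenvalues of the monodromy, $2\pi i\Theta$ is the logarithm of its unipotent part, and $\xi_\alpha$ is meromorphic with values in the corresponding generalized eigenspace. These spaces are $Q$-orthogonal and $\Theta$ is self-adjoint, so
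$$\|\eta_\tau\|^2=\sum_\alpha|\tau|^{2\alpha}\,Q\bigl(\exp(\Theta\log|\tau|^2)\,\xi_\alpha(\tau),\xi_\alpha(\tau)\bigr).$$
The average over $|\tau|=r$ is a convergent series in the functions $r^{2(\alpha+j)}(\log r)^i$, with $j\in\ZZ$ bounded below and $i$ bounded. Comparing its leading term with (\ref{integral}), we see that $e^{2\pi i\zeta_0}$ is an eigenvalue.

Since $\zeta_0=\ell(c_k-1)+e\beta$, this eigenvalue is a primitive $q$th root of unity. The monodromy is defined over $\QQ$, so all its $\varphi(q)$ conjugates are eigenvalues. On the other hand, $Y_0$ has a single singular point, of Milnor number $\mu_k$. By the vanishing cycle sequence, the monodromy is trivial on a subspace of $H$ of codimension at most $\mu_k$. Hence $\varphi(q)\leq\mu_k$ if $q>1$, and this is also true if $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Put $c_0=0$, and take $c_1,\ldots,c_n$ from Proposition~\ref{slope}. These lie in $[0,c]$, and $c_n=c$. We have $c-c_{k-1}\leq\sigma_{k-1}=3n/M_k$, while $\varphi(\den(c_k))\leq M_1\cdots M_k$ by Corollary~\ref{milnor}. Proposition~\ref{chain1} and Lemma~\ref{plane} finish the proof.
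\end{proof}

\begin{remark}\label{lower}
An inclusion $\cT_n\subseteq\cM_N$ forces $N\geq n$. Indeed, taking general elements of ideals gives $\cM_N\cap(0,1]\subseteq\cT_N$. The accumulation points of $\cT_N$ lie in $\cT_{N-1}\cup\{0\}$ by \cite{Kol1}, so its $(N+1)$st derived set is empty. The $n$th derived set of $\cT_n$ is not empty, since $\cT_n$ contains all sums of $n$ unit fractions that are at most $1$.
\end{remark}

\section{The proof for log canonical pairs}

We use the terminology of \cite{KM}. Call $(V,\Delta,D)$ a \emph{standard triple} if $V$ is normal and
$$\Delta=\sum_i\Bigl(1-\frac1{m_i}\Bigr)P_i,\qquad D=\sum_i\frac{k_i}{m_i}P_i,$$
with distinct prime divisors $P_i$, $m_i\in\ZZ_{>0}\cup\{\infty\}$ and $k_i\in\ZZ_{\geq0}$. Let $\cN_0$ be the set of unit fractions. For $d\geq1$, let $\cN_d$ consist of $\cN_{d-1}$ and of those rational $c>0$ for which there is a standard triple such that $V$ is projective of dimension $d$, $D\neq0$, the pair $(V,\Delta+cD)$ is lc, and $K_V+\Delta+cD\equiv0$. Note that $\cN_d\subseteq(0,1]$.

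Standard triples are preserved by adjunction, in the following sense. Suppose that $(V,\Delta+cD)$ is lc, that $D$ is $\QQ$-Cartier, and that $\Supp D$ contains no lc center. If $S$ is the normalization of a component of $\lfloor\Delta\rfloor$, then
$$(K_V+\Delta+cD)|_S=K_S+\Delta_S+cD|_S$$
defines an lc pair, and $(S,\Delta_S,D|_S)$ is standard. Indeed, a prime divisor of $S$ either has coefficient $1$, in which case it is not in $D|_S$, or has coefficient $1-\frac1m+\frac1m\sum r_ib_i<1$. Here the $b_i$ are the coefficients of $\Delta+cD$ along the other components, and $m>0$ and $r_i\geq0$ are integers (see \cite[Chapter~16]{K+}). The inequality forces $\sum_{m_i>1}r_i\leq1$, which gives the required form.

The next lemma, and the reduction to Picard number one after it, follow \cite{MP} and \cite[\S5, \S11]{HMX}.

\begin{lemma}\label{drop}
Let $(V,\Delta,D)$ be a standard triple of dimension $d\geq1$, with $D$ $\QQ$-Cartier, and let $c>0$ be a rational number such that $(V,\Delta+cD)$ is lc. Then $c\in\cN_{d-1}$ in each of the following cases.
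\begin{enumerate}
\item[a)] Some lc center of $(V,\Delta+cD)$ is contained in $\Supp D$.
\item[b)] $V$ is projective, $K_V+\Delta+cD\equiv0$, $D$ is ample, and $\lfloor\Delta\rfloor\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) We may assume that $c\notin\cN_0$, so no component of $D$ has coefficient $1$ in $\Delta+cD$. Let $Z$ be maximal among the lc centers contained in $\Supp D$. Take a $\QQ$-factorial dlt modification $\pi\colon Y\to V$ (see \cite[\S3.3]{HMX}), and write $\pi^*D=D_Y+F$, with $D_Y$ the strict transform. Some lc center on $Y$ maps onto $Z$. It is not contained in $\Supp D_Y$, because the pair on $Y$ is dlt, so it lies in $\Supp F$. After shrinking $V$ around the generic point of $Z$, every component of $F$ maps onto $Z$, by maximality.

By the Negativity Lemma, $F$ is not $\pi$-nef over any neighborhood of this generic point. A contracted curve that is negative on $F$ lies in $\Supp F$ and meets $D_Y$. Hence $S\cap D_Y$ dominates $Z$ for some component $S$ of $F$. We apply adjunction to $S$, and restrict to a general fiber of the Stein factorization of $S\to Z$.

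b) If $d=1$, then $V=\PP^1$ and $\Delta=S+\Delta'$, with $S$ a point and $\deg\Delta'+c\deg D=1$. Thus $\Delta'=(1-1/m)P$ for some $m\geq1$, and $1/c=m\deg D$ is an integer. If $d\geq2$, we may assume by a) that $\Supp D$ contains no lc center. We then apply adjunction to a component of $\lfloor\Delta\rfloor$, on which $D$ is nonzero by ampleness.
\end{proof}

We need the following case of \cite[Theorem~1.3]{HMX}. There is $\nu_d>0$ such that, if $(W,\Theta)$ is a projective lc pair of dimension $d$ with coefficients in $\{1-1/m\mid m\geq1\}\cup\{1\}$ and $K_W+\Theta$ is big, then $\vol(K_W+\Theta)\geq\nu_d$.

\begin{proposition}\label{near}
For every $d\geq1$ there is $C_d$ with the following property. For each $c\in\cN_d\smallsetminus\cN_{d-1}$, there is $c'\in\cN_{d-1}\cup\{0\}$ such that $c'<c$ and
$$\den(c)\leq C_d\,(c-c')^{-(d+1)}.$$
\end{proposition}

\begin{proof}
Write $c=p/q$ in lowest terms. Suppose that $\alpha>0$ is rational and that $[c-\alpha,c)$ does not meet $\cN_{d-1}\cup\{0\}$; in particular, $\alpha<c$. We will show that
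\begin{equation}\label{goal}
q\leq\nu_d^{-1}\bigl((d+1)/\alpha\bigr)^{d+1}.
\end{equation}
Taking $\alpha$ slightly too large for (\ref{goal}) to hold then proves the proposition, with $C_d=2(d+1)^{d+1}/\nu_d$.

\emph{Step 1.} Let $(V,\Delta,D)$ be a triple that exhibits $c\in\cN_d$. After a dlt modification, $V$ is $\QQ$-factorial and $(V,\Delta)$ is dlt. Since $K_V+\Delta\equiv-cD$ is not pseudo-effective, an MMP for it with scaling of an ample divisor ends with a Mori fiber space \cite[Corollary~1.3.3]{BCHM}. We replace $V$ by this model. The pair $(V,\Delta+cD)$ is still lc, with numerically trivial log canonical divisor, and $D$ is relatively ample.

We now use three times that $c\notin\cN_{d-1}$. Restricting to a general fiber shows that the base is a point. Lemma~\ref{drop}b) gives $\lfloor\Delta\rfloor=0$, so $(V,\Delta)$ is klt. Lemma~\ref{drop}a) then shows that $(V,\Delta+cD)$ is klt.

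\emph{Step 2. We have $\vol(D)\geq\nu_d$.} Let $\pi\colon W\to V$ be a log resolution. Obtain $\Theta$ from the strict transform of $\Delta$ by giving coefficient $1$ to the components of $D$ and to the exceptional divisors. Then
$$F=K_W+\Theta-\pi^*(K_V+\Delta+cD)\equiv K_W+\Theta$$
is effective, and its support contains that of $\pi^*D$. Hence $F$ is big. Moreover $\pi_*F=\sum_{k_i>0}\frac{1-k_ic}{m_i}P_i\leq D$, so $\vol(D)\geq\vol(F)\geq\nu_d$.

\emph{Step 3. The pair $(V,\Delta+\alpha G)$ is klt for every effective $\QQ$-divisor $G\equiv D$.} We adapt the argument of \cite[\S6]{HMX}. If the assertion fails, let $\eta\in(0,\alpha]$ be the smallest number for which
$$B_\eta=\Delta+(c-\eta)D+\eta G$$
is not a klt boundary. Then $(V,B_\eta)$ is lc and has an lc place $S$. For rational $\eta'$ slightly smaller than $\eta$, the pair $(V,B_{\eta'})$ is klt and $S$ has log discrepancy less than $1$. By \cite[Corollary~1.4.3]{BCHM}, there is a $\QQ$-factorial model $Y\to V$ on which $S$ is a divisor and no other divisor is exceptional. Subtract a small multiple of $S$ from the crepant pull-back of $B_{\eta'}$, and run the MMP for the resulting klt pair. It ends with a Mori fiber space $Y'\to T$ on which $S$ is relatively ample.

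Let $\Delta'$, $D'$ and $G'$ be the strict transforms on $Y'$, with the component $S$ omitted. The triple $(Y',S+\Delta',D')$ is standard. Since $K_V+B_\eta\equiv0$, the pair $(Y',S+\Delta'+(c-\eta)D'+\eta G')$ is lc. If $L_t=K_{Y'}+S+\Delta'+tD'$, then
$$L_{c-\eta}\equiv-\eta G'\quad\text{and}\quad L_c\equiv aS,$$
where $a>0$ is the log discrepancy of $S$ for $(V,\Delta+cD)$. It follows that $D'$ is relatively ample, and that $L_t\equiv_T0$ for some rational $t\in[c-\eta,c)$.

If $(Y',S+\Delta'+tD')$ is lc, then Lemma~\ref{drop}b), applied to a general fiber, gives $t\in\cN_{d-1}$. Otherwise $\lct(Y',S+\Delta';D')$ lies in $[c-\eta,t)$, and it belongs to $\cN_{d-1}$ by Lemma~\ref{drop}a). Both conclusions contradict the choice of $\alpha$.

\emph{Step 4.} We finish with a dimension count on a cone, related to the comparison of local volumes with alpha invariants in \cite{Zhu}. Choose integers $i_0,j_0$ with $i_0q+j_0p=1$, and put
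$$H=i_0D-j_0(K_V+\Delta)\equiv D/q.$$
Let $R=\bigoplus_{j\geq0}H^0(V,\lfloor jH\rfloor)$ and $C={\rm Spec}\,R$, a normal variety of dimension $d+1$. It is finite over the usual cone defined by a Cartier multiple of $H$. In codimension one this map ramifies only over the $P_i$. The ramification index there is the denominator of the coefficient of $P_i$ in $H$, which divides $m_i$. So the crepant pull-back $\Delta_C$ of the cone over $\Delta$ is effective.

The cone over a klt pair $(V,B)$ is klt if $-(K_V+B)$ is $\QQ$-linearly equivalent to a positive multiple of the polarization \cite[Lemma~3.1]{Kol2}, and finite crepant pull-backs of klt pairs are klt \cite[Proposition~5.20]{KM}. Numerical and $\QQ$-linear equivalence agree on $V$, since $(V,\Delta)$ is log Fano. Step~3 and the inequality $\alpha<c$ therefore show that, for $j\geq1$, the pair
\begin{equation}\label{cone}
\Bigl(C,\ \Delta_C+\frac{\alpha q}{j}\divi(\phi)\Bigr)
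\end{equation}
is klt for every nonzero homogeneous $\phi\in R$ of degree at most $j$.

The same holds for any $\phi=\phi_0+\cdots+\phi_r$ with $\phi_i\in R_i$, $\phi_r\neq0$ and $r\leq j$. Indeed, consider the analogous pair on $C\times\AAA^1$ defined by $\sum_i\lambda^{r-i}\phi_i$. It is klt near $\lambda=0$ by inversion of adjunction \cite[Theorem~5.50]{KM}. Its non-klt locus is closed and invariant under a contracting ${\mathbf G}_m$-action, hence empty. Over $\lambda\neq0$ this pair is the product of (\ref{cone}) with ${\mathbf G}_m$, so (\ref{cone}) is klt.

Consequently, every nonzero element of $R_0\oplus\cdots\oplus R_j$ has multiplicity less than $(d+1)j/(\alpha q)$ at a fixed smooth point of $C$. The dimension of this space is asymptotic to $\vol(H)j^{d+1}/(d+1)!$. Comparing with the dimension of the space of jets at that point, we obtain
$$\frac{\vol(D)}{q^d}=\vol(H)\leq\Bigl(\frac{d+1}{\alpha q}\Bigr)^{d+1}.$$
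With Step~2, this gives (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Condition ii) implies i), since $1-b=\lct(\AAA^1,bP;P)$ for a point $P$. For the converse, let $c=\lct(X,\Delta;D)\in\LCT_n(I)$. We may assume that $c>0$.

Suppose first that $\Delta$ is reduced. Then $(X,\Delta,D)$ is a standard triple, and $c\in\cN_{n-1}$ by Lemma~\ref{drop}a). Apply Proposition~\ref{near} repeatedly, until we reach $0$ or a unit fraction, and in the latter case append $0$. This gives a sequence $0=c_0<\cdots<c_l=c$ as in Lemma~\ref{chain2}, with $C$ depending only on $n$. Hence $c\in\Sigma_N$, with $N$ depending only on $n$.

We reduce the general case to this one by adding variables. Suppose that $1-b\in\cM_{N'}$ for all $b\in I$. The set $\cM_{N'}\cap(0,1]\subseteq\cT_{N'}$ satisfies the ACC, so the nonzero elements of $I$ are bounded below by some $\delta\in(0,1]$.

Since $c>0$, no lc center of $(X,\Delta)$ lies in $\Supp D$. So $D$ remains integral on a dlt modification, and we may assume that $X$ is $\QQ$-factorial, after adding $1$ to $I$. Replace $X$ by a small affine neighborhood of a point at which the threshold is $c$. The coefficients of the components of $\Delta$ through this point sum to at most $n$ by \cite[Theorem~18.22]{K+}, so there are at most $n/\delta$ such components. Their index one covers are \'etale in codimension one, and do not change $c$. We may thus assume that
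$$\Delta=\lfloor\Delta\rfloor+\sum_{i=1}^rb_i\divi(h_i),\qquad b_i\in I\cap(0,1),\quad r\leq n/\delta.$$

Choose monomial ideals $\frb_i$ with threshold $1-b_i$, in disjoint sets of $N'$ new variables. On $X'=X\times\AAA^{rN'}$, consider the boundary $\lfloor\Delta\rfloor+tD$ together with the ideal $\prod_i((h_i)+\frb_i)$. On the product of a log resolution of $(X,\Delta+D)$ with $\AAA^{rN'}$, all these data are monomial. Hence they are lc if and only if
$$A_{X,\lfloor\Delta\rfloor+tD}(u)\geq\sum_i\bigl(\min\{u(h_i),w_i(\frb_i)\}-A(w_i)\bigr)$$
for all monomial valuations $u$ on the resolution and $w_i$ on $\AAA^{N'}$; the left-hand side is the log discrepancy of $u$ for the indicated pair. We have $A(w_i)\geq(1-b_i)w_i(\frb_i)$, and equality can be achieved for any prescribed value of $w_i(\frb_i)$. So the maximum over $w_i$ of the $i$th summand is $b_iu(h_i)$. The condition therefore says exactly that $(X,\Delta+tD)$ is lc.

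By Bertini's Theorem, the condition is unchanged if we replace each ideal $(h_i)+\frb_i$ by the divisor of a general element. Thus $c$ is the threshold of $D\times\AAA^{rN'}$ for an lc pair with reduced boundary, of dimension at most $n+nN'/\delta$. The first case now applies.
\end{proof}

We end with the resulting description of the sets of thresholds that occur in bounded dimension.

\begin{corollary}\label{characterization}
For a set $T\subseteq(0,1]$, the following are equivalent.
\begin{enumerate}
\item[i)] $T\subseteq\cT_n$ for some $n$.
\item[ii)] $T\subseteq\LCT_n(\{1\})$ for some $n$.
\item[iii)] For some $m$, every element of $T$ is a sum of $m$ fractions $p/q$ with $p^2\leq q$.
\item[iv)] $T\subseteq\cM_N$ for some $N$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly i) implies ii). Theorem~\ref{general} shows that ii) implies iii), since unit fractions lie in $\cS$. Lemma~\ref{plane} shows that iii) implies iv). Finally, $\cM_N\cap(0,1]\subseteq\cT_N$.
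\end{proof}

\end{document}
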